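# Quantitative rigidity in Banach's isometric conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Banach's isometric conjecture was proved over ℝ and ℂ in 2026. We prove a quantitative form with an explicit exponent, in every dimension, over ℝ, ℂ and ℍ. For example, if the complex hyperplanes of a complex normed space of dimension $n+1\ge3$ are pairwise $(1+\varepsilon)$-isomorphic, even just as real spaces, then the space is $(1+C_n\varepsilon^{1/n})$-isomorphic to a Hilbert space. In many cases we obtain a rate that is optimal up to logarithms.

## 1. Introduction

Let $\mathbb F\in\{\mathbb R,\mathbb C,\mathbb H\}$, let $d=\dim_{\mathbb R}\mathbb F$, and fix $n\ge2$. Scalars act on the right. Dimensions and subspaces are over $\mathbb F$ unless stated otherwise. Constants $c,C>0$ depend only on $n$ and $\mathbb F$.

We use the logarithmic Banach–Mazur distance $\log\inf\|T\|\|T^{-1}\|$. For a normed space $X$ with $\dim X>n$, define:

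- $\varepsilon_n(X)$, the supremum of the distances between two $n$-dimensional subspaces of $X$;
- $\varepsilon_n^{\mathbb R}(X)$, the same supremum when $T$ need only be real-linear;
- $\delta(Y)$, the distance from a finite-dimensional space $Y$ to Hilbert space;
- $\delta_n(X)$, the supremum of $\delta(Y)$ over $n$-dimensional $Y\subset X$.

Averaging an inner product over the unit scalars shows that $\delta(Y)$ is the same for real-linear and $\mathbb F$-linear maps. The triangle inequality gives
$$\varepsilon_n^{\mathbb R}(X)\le\varepsilon_n(X)\le2\delta_n(X).\tag{1}$$
Banach's conjecture says that $\varepsilon_n(X)=0$ forces $X$ to be an inner product space.

### Previous results

Gromov [G] proved the conjecture for even $n$ and in large codimension. Bor, Hernández Lamoneda, Jiménez-Desantiago and Montejano [BHJM] treated real $n\equiv1\pmod4$, $n\ne133$. Bracho and Montejano [BM] treated complex $n\equiv1\pmod 4$, and Ivanov, Mamaev and Nordskova [IMN] treated real $n=3$. In 2026 Lu and Yang [LY] completed the real case; see also the earlier claim [Z]. Dai, Deng, Shi, Wu and Yang [D+] adapted the Lu–Yang method to complete the complex case.

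By compactness, these theorems imply that $\delta_n\to0$ as $\varepsilon_n\to0$, but they give no rate. To my knowledge, the only general rate known in fixed dimension is for real $n=2$. There Aishwarya and Faifman [AF], who posed the stability problem for all $n$, proved
$$\delta(X)\le C(\dim X)^2\,\varepsilon_2(X)^{1/3}.\tag{2}$$

### New results

Put $m=d(n-1)$.

**Theorem A.** *For every $n\ge2$ and every normed space $X$ over $\mathbb F$ of dimension $n+1$,*
$$\delta(X)\le C\,\varepsilon_n^{\mathbb R}(X)^{2/(m+2)}.$$
*If $\|\cdot\|^{2j}$ is a real polynomial for some integer $j\geq 1$, then also $\delta(X)\le Cj^m\varepsilon_n^{\mathbb R}(X)$. Consequently the same bounds hold for $\delta_n(X)$ whenever $n<\dim X\le\infty$.*

The exponent is $2/(n+1)$ over ℝ, $1/n$ over ℂ, and $1/(2n-1)$ over ℍ. The theorems of [BM], [LY] and [D+] are the case $\varepsilon_n=0$, for which we claim no novelty.

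**Theorem B.** *Let $\dim X>n$ and $\varepsilon=\varepsilon_n(X)>0$. Assume one of the following:*

1. *$\dim X\ge2n$;*
2. *$\mathbb F=\mathbb C$ and $n$ is even; or $\mathbb F=\mathbb R$ and $n\neq6$ is even; or $\mathbb F=\mathbb H$ and $n\not\equiv11\pmod{12}$.*

*Then*
$$\delta_n(X)\le C\varepsilon\log^4(2+1/\varepsilon).$$
*For $\mathbb F=\mathbb R$ and $n=2$, the power $4$ can be replaced by $2$.*

By (1), Theorem B is optimal up to the logarithm, and the linear dependence on $\varepsilon$ for polynomial norms is optimal.

**Corollary C.** *If $n<N=\dim X<\infty$, each of these bounds on $\delta_n(X)$, multiplied by $C\log N$, bounds $\delta(X)$. In particular, for real normed spaces (2) improves to*
$$\delta(X)\le C(\log N)\,\varepsilon\log^2(2+1/\varepsilon),\qquad\varepsilon=\varepsilon_2(X).$$

We do not claim that the exponent $2/(m+2)$ is sharp. The constants are obtained partly by compactness.

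### Method

Approximate isometries do not form a group, so the principal bundles used in the exact proofs are not available. Our substitute is Proposition 3.3: an estimate that holds at one point, in every hyperplane through that point, propagates to all points. We apply it at the contact points of the unit ball with its optimal ellipsoids. This gives enough regularity to pass to a linearized problem, which Proposition 4.3 solves. Theorem B comes from a spectral gap for a measure concentrated on approximate symmetries.

## 2. Preliminaries

We write $|\cdot|$ for Euclidean norms and $S(H)$ for the unit sphere of a Euclidean space $H$. Norms of functions are sup norms.

Let $r$ be a norm with unit ball $K$ on a Euclidean space $H$ of real dimension $k$. As in [AF, LY], we normalize by the ellipsoid of inertia:
$$\operatorname{Cov}(r)=\frac{k+2}{\operatorname{vol}K}\int_Kx\otimes x\,dx,\qquad B(r)=\operatorname{Cov}(r)^{1/2},\qquad \tilde r=r\circ B(r).$$
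Then $\operatorname{Cov}(\tilde r)=\operatorname{Cov}(|\cdot|)=I$. The construction commutes with Euclidean isometries. In particular, $B(r)$ is $\mathbb F$-linear if $r$ and $|\cdot|$ are norms over $\mathbb F$.

**Lemma 2.1.** *The following hold with constants depending only on $k$.*

*(a) If $e^{-t}r\le r'\le e^tr$, then $e^{-Ct}\operatorname{Cov}(r)\le\operatorname{Cov}(r')\le e^{Ct}\operatorname{Cov}(r)$.*

*(b) $c|x|\le\tilde r(x)\le C|x|$.*

*(c) If $(H,r)$ and $(H',r')$ are at real-linear distance at most $\varepsilon$, there is a real-linear Euclidean isometry $A:H\to H'$ with $|\tilde r'(Ay)-\tilde r(y)|\le C\varepsilon|y|$. If the $\mathbb F$-linear distance is at most $\varepsilon$, then $A$ can be chosen $\mathbb F$-linear.*

*Proof.* Part (a), with $C=2k+2$, follows from the inclusions between the unit balls. Part (b) follows by applying (a) to $\tilde r$ and the norm of its John ellipsoid.

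In (c), John's theorem lets us assume $\varepsilon\le\log k$. Choose $T$ with $e^{-\varepsilon}\tilde r\le\tilde r'\circ T\le e^\varepsilon\tilde r$. Since $\operatorname{Cov}(\tilde r'\circ T)=(T^*T)^{-1}$, part (a) gives $T^*T=I+O(\varepsilon)$. Take $A=T(T^*T)^{-1/2}$ and use (b). ∎

We use three classical facts, for integers $L\ge1$.

- **Jackson's theorem** [NS]. On a sphere there is a linear contraction $J_L$ of the continuous functions, with values in the polynomials of degree at most $L$. It commutes with isometries and satisfies $\|J_L\phi-\phi\|\le C\operatorname{Lip}(\phi)/L$.
- **Bernstein's inequality.** A polynomial $P$ of degree at most $L$ satisfies $\|\nabla P\|\le L\|P\|$ on the sphere, where $\nabla$ is the spherical gradient.
- **Milnor's bound** [M]. A subset of $\mathbb R^s$ defined by boundedly many polynomial equations and non-strict inequalities of degree $O(L)$ has $O(L^s)$ components. By stereographic projection, the same holds in $S^s$.

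In Sections 3–5, $V=\mathbb F^{n+1}$ has its standard Euclidean structure, and $S=S(V)$ has dimension $D=d(n+1)-1$. For $u\in S$ put $H_u=(u\mathbb F)^\perp$. Fix $u_0\in S$, and set
$$E=H_{u_0},\qquad \mathcal F=\{(u,x)\in S\times S:x\in H_u\}.$$
Since $n\ge2$, any two vectors of $V$ lie in a common $H_u$.

## 3. A propagation estimate

The first lemma is a quantitative Sard theorem in the spirit of Yomdin [Y]. Its proof uses the ridge-and-valley curves of D'Acunto and Kurdyka [DK].

**Lemma 3.1.** *Let $P$ be a polynomial of degree at most $L$ on $S^m$, and let $\gamma>0$. Then $Z=P(\{|\nabla P|\le\gamma\})$ is a union of at most $CL^m$ closed intervals or points, and has measure at most $CL^{m-1}\gamma$.*

*Proof.* On the sphere, $|\nabla P|^2$ is a polynomial of degree at most $2L$. Milnor's bound gives the first claim.

For $a\in\mathbb R^{m+1}$, put $Q(y)=|\nabla P(y)|^2+\langle a,y\rangle$ and
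$$\Gamma=\{y\in S^m:\nabla P(y)\ne0,\ \nabla P(y)\wedge\nabla Q(y)=0\}.$$
Where $\nabla P\neq0$, the component of $\nabla Q$ orthogonal to $\nabla P$ is a section of a bundle of rank $m-1$. It depends submersively on $a$. By parametric transversality, we can choose $|a|\le\gamma^2$ so that $\Gamma$ is a smooth curve or is empty.

Almost every great sphere $S^{m-1}$ is transverse to $\Gamma$. The intersection is then discrete and semialgebraic, hence finite. For small $t>0$ it is therefore defined within $S^{m-1}$ by $|\nabla P\wedge\nabla Q|^2=0$ and $|\nabla P|^2\ge t$. By Milnor's bound it has at most $CL^{m-1}$ points. Crofton's formula gives $\operatorname{length}\Gamma\le CL^{m-1}$.

Let $b\in Z$ be a regular value of $P$. A minimum point of $Q$ on $\{P=b\}$ lies on $\Gamma$ and satisfies $|\nabla P|^2\le3\gamma^2$. So, apart from the null set of critical values, $Z$ is contained in $P(\Gamma\cap\{|\nabla P|\le\sqrt3\gamma\})$. This set has measure at most $\sqrt3\gamma\operatorname{length}\Gamma$. ∎

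**Lemma 3.2.** *Let $M\subset\mathcal F$, and suppose that the projection $u:M\to S$ is a fibre bundle. Suppose that its fibres are nonempty compact submanifolds of the spheres $S(H_u)$, possibly with boundary, and that some fibre $M_0$ is a proper subset of its sphere. Then the other projection $x:M\to S$ is onto, and $D$ is odd.*

*Proof.* Use rational cohomology. The fibre $M_0$ is a proper compact submanifold of a sphere of dimension $dn-1\le D-1$, so $H^{D-1}(M_0)=0$.

The base $S$ is simply connected. In the Serre spectral sequence, the only differential that could hit $H^D(S;H^0(M_0))$ starts at $H^0(S;H^{D-1}(M_0))=0$. Hence $u^*:H^D(S)\to H^D(M)$ is injective.

The homotopy $u\cos t+x\sin t$ shows that $u$, $x$ and $-u$ are homotopic as maps $M\to S$. Thus $x^*\ne0$ on $H^D(S)$, so $x$ is onto. Also $u^*=(-1)^{D+1}u^*$, so $D$ is odd. ∎

**Proposition 3.3.** *Let $\Psi:\mathcal F\to\mathbb R$ be continuous, write $\Psi_u=\Psi(u,\cdot)$, and let $\eta>0$. Assume:*

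*(i) each $\Psi_u$ is $\Lambda$-Lipschitz and invariant under unit scalars;*

*(ii) for each $u$ there is a real-linear Euclidean isometry $A_u:E\to H_u$ with $\|\Psi_u\circ A_u-\Psi_{u_0}\|\le\eta$;*

*(iii) there is $x_0\in S$ such that $\Psi(u,x_0)\le0$ whenever $x_0\in H_u$.*

*Then, for every integer $L\ge1$,*
$$\Psi\le C(\Lambda/L+L^m\eta)\quad\text{on }\mathcal F.$$

No continuity of $u\mapsto A_u$ is assumed.

*Proof.* The polynomials of degree at most $L$ on the spheres $S(H_u)$ form a smooth vector bundle over $S$. The map $u\mapsto J_L\Psi_u$ is a continuous section. Choose a smooth section $P_u$ with $\|P_u-J_L\Psi_u\|\le\eta$, and put $P=J_L\Psi_{u_0}$. By Jackson and Bernstein,
$$\|P_u-\Psi_u\|\le t:=C\Lambda/L+\eta,$$
$$\|P_u\circ A_u-P\|\le2\eta,\qquad\|\nabla(P_u\circ A_u-P)\|\le2L\eta.\tag{3}$$

The polynomial $P$ is invariant under unit scalars. Identify $E$ with $\mathbb F^n$. Every orbit of the unit scalars in $S(E)$ meets the sphere $S^m=\{y\in S(E):y_1\in\mathbb R\}$. So the values of $P$ on $\{|\nabla P|\le2L\eta\}$ lie in the set $Z$ given by Lemma 3.1 for $P|_{S^m}$ and $\gamma=2L\eta$.

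The closed $2\eta$-neighbourhood of $Z$ has measure at most $CL^m\eta$. By (3), it contains every critical value of every $P_u$. Hence some number $b$ with $t<b\le t+CL^m\eta$ is a regular value of all the $P_u$ simultaneously.

Suppose that $M=\{(u,x)\in\mathcal F:P_u(x)\ge b\}$ is nonempty. It is a compact manifold with boundary, and the projection $u$ is a submersion on both $M$ and $\partial M$. By Ehresmann's theorem, $u:M\to S$ is a fibre bundle. No fibre contains $x_0$, because $P_u(x_0)\le t<b$ whenever $x_0\in H_u$. So some fibre is proper, while $x:M\to S$ is not onto. This contradicts Lemma 3.2.

Therefore $M$ is empty, and $\Psi\le b+t$. ∎

## 4. Exact and linearized rigidity

Let $\mathcal V$ be the principal $O(E)$-bundle over $S$ consisting of pairs $(u,A)$, where $A:E\to H_u$ is a real-linear Euclidean isometry.

Lemma 4.1 and Proposition 4.2 follow the ideas of [G], [LY] and [D+]. We include proofs because we need real-linear maps over all three fields.

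**Lemma 4.1.** *Let $\Phi:\mathcal V\to C(S(E))$ be continuous, with $\Phi(u,A\rho)=\Phi(u,A)\circ\rho$ for $\rho\in O(E)$. Suppose that its image is a single orbit $\{h\circ\rho:\rho\in O(E)\}$.*

*(a) If $D$ is even, then $h$ is constant.*

*(b) If $D$ is odd, there is a continuous map $S\to\mathcal V$, $z\mapsto(u_z,A_z)$, such that $\Phi(u_z,A_z)=h$ and $z\mapsto u_z$ has degree $\kappa\ne0$. It can be chosen $C^1$ if $\Phi$ is $C^1$.*

*Proof.* Let $G$ be the stabilizer of $h$, and let $\Pi_L$ be the $L^2$-projection onto polynomials of degree at most $L$. The stabilizers of $\Pi_Lh$ form a decreasing chain of compact Lie groups with intersection $G$. So they equal $G$ for large $L$.

For such $L$, the map $\Pi_L\Phi$ is equivariant onto an embedded copy of $G\backslash O(E)$. The preimage of $\Pi_Lh$ is $\mathcal G=\Phi^{-1}(h)$. Local sections of $O(E)\to G\backslash O(E)$ show that $\mathcal G\to S$ is a principal $G$-subbundle, of class $C^1$ if $\Phi$ is.

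(a) If $h$ is not constant, then $Gy\ne S(E)$ for $y\in S(E)$. Lemma 3.2, applied to the bundle $\{(u,Ay):(u,A)\in\mathcal G\}$, shows that $D$ is odd.

(b) By Serre's theorem [S], the homotopy groups of a compact Lie group in positive even degrees are finite. The exact sequence $\pi_D(\mathcal G)\to\pi_D(S)\to\pi_{D-1}(G)$ therefore gives the required map. If $\mathcal G$ is $C^1$, replace this map by a homotopic $C^1$ map. ∎

Any continuous map $a:S\to S$ with $a(z)\perp u_z$ is homotopic to $z\mapsto u_z$. It therefore has degree $\kappa$ and is onto. Let $\omega$ be the $D$-form on $V$ given by the real determinant
$$\omega_x(v_1,\dots,v_D)=\det(x,v_1,\dots,v_D).$$

**Proposition 4.2.** *A norm $p$ on $V$ with $\varepsilon_n^{\mathbb R}=0$ is Euclidean.*

*Proof.* By Lemma 2.1(c), Lemma 4.1 applies to $\Phi(u,A)=\widetilde{p\circ A}$. Regard $h$ as a norm on $E$. By the parallelogram law, it suffices to show that $h$ is Euclidean. For even $D$ this is Lemma 4.1(a).

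Let $D$ be odd. Put $T_z=A_zB(p\circ A_z)$, so that $p\circ T_z=h$. For $y\ne0$, the map $z\mapsto T_zy/|T_zy|$ has degree $\kappa$, so it hits a point where $p$ is differentiable. Hence $h$ is differentiable away from $0$, and so is every $p|_{H_u}$. Thus the convex function $p$ has two-sided directional derivatives at every nonzero point, and is $C^1$ on $V\setminus\{0\}$.

Writing $\operatorname{Cov}$ in polar coordinates now shows that $\Phi$ is $C^1$. So we may take $z\mapsto T_z$ to be $C^1$. For $j=0,2$, the degree formula gives
$$\int_S(z\mapsto T_zy)^*(|x|^j\omega)=\kappa\,h(y)^{D+1+j}\int_{\{p=1\}}|x|^j\omega.$$
The last integral is positive, and the left side is a polynomial in $y$. So $h^{D+1}$ and $h^{D+3}$ are polynomials. Their quotient $h^2$ is a rational function whose $\frac{D+1}2$-th power is a polynomial. By unique factorization, $h^2$ is a polynomial, hence a quadratic form. ∎

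After linearization, the two identities above carry the same information, and the factorization step is lost. We replace it by the Andreotti–Frankel theorem [AnF]: *a smooth complex affine variety of complex dimension $s$ has no integral homology above degree $s$.*

**Proposition 4.3.** *Let $f:V\to\mathbb R$ be even, homogeneous of degree $2$, and $C^1$ away from $0$. Suppose that for every $u$ there is $(u,A)\in\mathcal V$ such that $f\circ A-f|_E$ is a real quadratic form. Then $f$ is a real quadratic form.*

*Proof.* Let $\Pi$ be the $L^2(S(E))$-projection onto quadratic forms. Apply Lemma 4.1 to $\Phi(u,A)=(I-\Pi)(f\circ A)$. If $D$ is even, then $h$ is constant. So $f$ is quadratic on every $H_u$, and hence on $V$ by the parallelogram law.

Let $D$ be odd. We obtain a $C^1$ family $A_z$ and a continuous family of quadratic forms $q_z$ with
$$f(A_zy)=h(y)+q_z(y),\qquad y\in S(E).\tag{4}$$

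*Step 1: $f$ is a polynomial on $S$.* The map $a_y(z)=A_zy$ has degree $\kappa$. Integrating (4) against $a_y^*\omega$ gives
$$\kappa\int_Sf\omega=\kappa\,h(y)\int_S\omega+\int_Sq_z(y)\,a_y^*\omega.$$
The last term is a homogeneous polynomial in $y$ of even degree $D+3$. So $h$ agrees on $S(E)$ with a homogeneous polynomial of that degree.

It follows that $|x|^{D+1}f(x)$ is a polynomial of degree at most $D+3$ on every $H_u$, and hence on every real affine line. By interpolation in each coordinate, it is a polynomial on $V$.

*Step 2: the degree is two.* Let $r\ge2$ be the least even integer such that a homogeneous polynomial $P$ of degree $r$ agrees with $f$ on $S$. Suppose that $r\ge4$. By (4),
$$P(A_zy)-P(A_{z'}y)=|y|^{r-2}(q_z-q_{z'})(y),\qquad y\in E.\tag{5}$$
Complexify the underlying real spaces, extend the inner product bilinearly, and put
$$\mathcal C=\{w\in V\otimes_{\mathbb R}\mathbb C:\langle w,w\rangle=0\}.$$
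Fix a nonzero $y\in\mathcal C\cap(E\otimes_{\mathbb R}\mathbb C)$. By (5), the number $b=P(A_zy)$ does not depend on $z$.

Suppose that $b\ne0$. The cone $\mathcal C$ is smooth away from $0$, and the radial derivative of $P$ on $\{P=b\}$ is $rb\ne0$. So $W=\mathcal C\cap\{P=b\}$ is a smooth affine variety of complex dimension $D-1$, and $H_D(W)=0$. Nonzero vectors of $\mathcal C$ have nonzero real part, so we can form the composition
$$S\longrightarrow W\longrightarrow S,\qquad z\mapsto A_zy,\qquad w\mapsto\operatorname{Re}w/|\operatorname{Re}w|.$$
Its value at $z$ is orthogonal to $u_z$, so it has degree $\kappa\neq0$. This contradicts $H_D(W)=0$. Hence $b=0$.

Every $w\in\mathcal C$ lies in the complexification of some $H_u$, and $z\mapsto u_z$ is onto. Therefore $P$ vanishes on $\mathcal C$. The irreducible polynomial $|x|^2$ then divides $P$, contradicting the minimality of $r$. ∎

## 5. Proof of Theorem A

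Write $X=(V,p)$, $\varepsilon=\varepsilon_n^{\mathbb R}(X)$ and $\sigma=e^{2\delta(X)}-1$. We may assume $\sigma>0$, so that $\varepsilon>0$ by Proposition 4.2. Choose $\mathbb F$-linear coordinates in which
$$|x|^2\le p(x)^2\le(1+\sigma)|x|^2,$$
and put
$$f(x)=\frac{p(x)^2-|x|^2}{\sigma}.$$
Then $0\le f(x)\le|x|^2$. By optimality of $\sigma$, there are $x_\pm\in S$ with $f(x_+)=1$ and $f(x_-)=0$. Let $\Lambda\ge1$ be the Lipschitz constant of $f$ on the Euclidean unit ball.

**Lemma 5.1.** *If $\sigma\le1$, then $\Lambda\le5\sigma^{-1/2}$. If in addition $p^{2j}$ is a polynomial, then $\Lambda\le6j$.*

*Proof.* Let $\xi$ be a subgradient of $p^2$ at a point $x$ with $|x|\le1$. For $|v|=1$ and $t=\sqrt\sigma$, convexity gives
$$t\langle\xi,v\rangle\le p(x+tv)^2-p(x)^2\le2t\langle x,v\rangle+5\sigma.$$
So $|\xi-2x|\le5\sqrt\sigma$. This proves the first claim, and also the second when $j\sigma\ge1$.

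If $j\sigma<1$, then $0\le p^{2j}-1\le2j\sigma$ on $S$. Bernstein's inequality gives $|\nabla p^{2j}|\le4j^2\sigma$. Since $p\ge1$ on $S$, the spherical gradient of $f$ has length at most $4j$. The radial derivative is at most $2$. ∎

**Proposition 5.2.** *There is $\tau_0=\tau_0(n,\mathbb F)\in(0,1]$ such that, whenever $0<\sigma\le1$ and $L\ge1$ is an integer,*
$$\tau:=\sqrt\sigma+\frac\Lambda L+\frac{L^m\varepsilon}\sigma\ \ge\ \tau_0.$$

*Proof. Step 1: normalized sections.* Put $B_u=B(p|_{H_u})$. It is $\mathbb F$-linear and continuous in $u$, and $\|B_u-I\|\le C\sigma$ by Lemma 2.1(a). For $x\in H_u$ define
$$q_u(x)=\frac{|B_ux|^2-|x|^2}\sigma,\qquad F_u(x)=\frac{p(B_ux)^2-|x|^2}\sigma=f(B_ux)+q_u(x).$$
Then $|q_u(x)|\le C_0|x|^2$. On the ball of radius $2$, the function $F_u$ is $C\Lambda$-Lipschitz and
$$|F_u-f-q_u|\le C\Lambda\sigma\le C\sqrt\sigma.\tag{6}$$
By Lemma 2.1(b),(c), there are real-linear Euclidean isometries $A_u:E\to H_u$ such that, on the ball of radius $2$,
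$$|F_u\circ A_u-F_{u_0}|\le C\varepsilon/\sigma.\tag{7}$$

*Step 2: second differences.* Write $\Delta_v\phi(x)=\phi(x+v)+\phi(x-v)-2\phi(x)$. Since $0\le f\le|\cdot|^2$, the choice of $x_\pm$ gives
$$\Delta_vf(x_+)\le2|v|^2,\qquad-\Delta_vf(x_-)\le0.$$
Also $\Delta_vq_u=2q_u(v)$. Define continuous functions on $\mathcal F$ by
$$\Psi^\pm(u,x)=\max_{v\in H_u,\ |v|\le1}\Big(\pm\Delta_vF_u(x)-(2+2C_0)|v|^2\Big).$$
They are $C\Lambda$-Lipschitz in $x$ and invariant under unit scalars. By (7), they satisfy condition (ii) of Proposition 3.3 with $\eta=C\varepsilon/\sigma$. By (6), $\Psi^\pm(u,x_\pm)\le C\sqrt\sigma$ whenever $x_\pm\in H_u$.

Proposition 3.3, applied to $\Psi^\pm-C\sqrt\sigma$, gives $\Psi^\pm\le C\tau$ everywhere. Any two vectors $x,v$ lie in some $H_u$. Using (6) again, and then homogeneity, we obtain
$$|\Delta_vf(x)|\le C(|v|^2+\tau|x|^2)\qquad(x,v\in V,\ |v|\le|x|).\tag{8}$$

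*Step 3: first differences.* Let $x\in S$ and $0<|v|\le1$. Choose an integer $s\ge0$ with $\frac12<2^s|v|\le1$. We have the telescoping identity
$$f(x+v)-f(x)=2^{-s}\big(f(x+2^sv)-f(x)\big)-\sum_{i=0}^{s-1}2^{-i-1}\Delta_{2^iv}f(x+2^iv).$$
Estimate (8) applies to every term of the sum. Hence
$$|f(x+v)-f(x)|\le C(|v|+\tau).\tag{9}$$

*Step 4: passing to the limit.* Suppose that the proposition fails. Take norms $p_i$ and integers $L_i$ with $\tau_i\to0$.

By (9), the bounded functions $f_i$ are asymptotically equicontinuous on $S$. The Arzelà–Ascoli argument gives a subsequence converging uniformly on $S$. By homogeneity it converges locally uniformly on $V$, to a continuous even function $f_\infty$ that is homogeneous of degree $2$.

By (8), $|\Delta_vf_\infty(x)|\le C|v|^2$ for $|v|\le|x|$. So $f_\infty$ is locally both semiconvex and semiconcave on $V\setminus\{0\}$, and hence $C^1$ there.

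Fix $u$. Along a further subsequence, $A_u$, $q_u$ and $q_{u_0}$ converge. The errors in (6) and (7) are $O(\tau_i)$. So $f_\infty\circ A-f_\infty|_E$ is a quadratic form, where $A$ is the limiting isometry. Since $u$ was arbitrary, Proposition 4.3 shows that $f_\infty$ is a quadratic form.

For large $i$ we have $|f_i-f_\infty|\le\frac14$ on $S$. The quadratic form $|x|^2+\sigma_if_\infty(x)$ then lies between $(1-\sigma_i/4)p_i^2$ and $(1+\sigma_i/4)p_i^2$. By the definition of $\sigma_i$,
$$1+\sigma_i\le\frac{1+\sigma_i/4}{1-\sigma_i/4}\le1+\tfrac23\sigma_i,$$
a contradiction. ∎

*Proof of Theorem A.* Suppose first that $\sqrt\sigma\le\tau_0/3$. Taking $L=\lceil3\Lambda/\tau_0\rceil$ in Proposition 5.2 gives
$$\sigma\le C\Lambda^m\varepsilon.$$
By Lemma 5.1, this yields $\sigma^{1+m/2}\le C\varepsilon$ in general, and $\sigma\le Cj^m\varepsilon$ in the polynomial case. Since $\delta(X)\le\sigma$, both claims follow.

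Now suppose that $\sqrt\sigma\ge\tau_0/3$. These spaces form a compact subset of the Banach–Mazur compactum. On this set, $\varepsilon_n^{\mathbb R}$ is continuous, and it is positive by Proposition 4.2. So $\varepsilon\ge c$, while $\delta(X)\le C$ by John's theorem. Both claims hold after enlarging $C$.

The final assertion follows by placing each $n$-dimensional subspace inside an $(n+1)$-dimensional one. ∎

## 6. Proof of Theorem B

Let $G=G_n$ be $SO(n)$, $SU(n)$ or $Sp(n)$, according to $\mathbb F$. We use two published theorems.

**Leonard [L].** *In the cases listed in condition 2 of Theorem B, the principal bundle $G_n\to G_{n+1}\to G_{n+1}/G_n$ has no reduction to a proper closed connected subgroup.*

**Varjú [V].** *Let $G$ be a compact connected semisimple Lie group. For a probability measure $\mu$ on $G$, put $\operatorname{gap}_r(\mu)=1-\max\|\pi(\mu)\|$. Here $\pi(\mu)=\int\pi\,d\mu$, and $\pi$ ranges over the nontrivial irreducible unitary representations whose highest weight has length at most $r$. There are $c,r_0>0$, depending only on $G$, such that for all $\mu$ and $r\ge\max(r_0,2)$,*
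$$\operatorname{gap}_r(\mu)\ge c\,\operatorname{gap}_{r_0}(\mu)\,(\log r)^{-2}.$$

Fix an $n$-dimensional subspace $Y\subset X$. Passing to a subspace containing $Y$, we may assume that $X=(\mathbb F^N,p)$, with $N=2n$ in case 1 and $N=n+1$ in case 2. Let $\mathrm{St}$ be the connected manifold of $\mathbb F$-linear Euclidean isometric embeddings $\mathbb F^n\to\mathbb F^N$.

**Lemma 6.1.** *If $K\subset G$ is a proper closed subgroup, there is no continuous map $s:\mathrm{St}\to G/K$ with $s(A\rho)=\rho^{-1}s(A)$ for all $\rho\in G$.*

*Proof.* In case 2, composing $s$ with the natural map $G_{n+1}\to\mathrm{St}$ reduces Leonard's bundle to $K$. The base is a simply connected sphere, so the bundle reduces further to the identity component of $K$. This is impossible.

In case 1 (compare [G]), choose $A,A'\in\mathrm{St}$ with orthogonal ranges. The homotopy $(\cos t)A\rho+(\sin t)A'$ shows that the fibration $G\to G/K$, $\rho\mapsto\rho^{-1}s(A)$, is null-homotopic. Lifting this homotopy deforms the identity of $G$ into one fibre. This is impossible, because the identity has degree one. ∎

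*Step 1: approximate congruence.* Let $\Phi(A)$ be the restriction of $\widetilde{p\circ A}$ to $S(\mathbb F^n)$. Choose $A_0\in\mathrm{St}$ with range $Y$, and put $g=\Phi(A_0)$. By Lemma 2.1(b), $g$ is $C$-Lipschitz and $g\ge c$. We claim that, with $\eta=C\varepsilon$,
$$\text{for every }A\in\mathrm{St}\text{ there is }\rho\in G\text{ with }\|\Phi(A\rho)-g\|\le\eta.\tag{10}$$

Lemma 2.1(c) gives this with an $\mathbb F$-unitary $\rho$. Over ℍ that is enough. Over ℂ, multiply $\rho$ by a unit scalar to make its determinant $1$.

Over ℝ, consider the set of $A$ admitting such a $\rho$ of determinant $1$, and the set admitting one of determinant $-1$. These sets are closed and nonempty, and they cover $\mathrm{St}$, so they meet. Hence $\|g\circ R-g\|\le2\eta$ for some orthogonal $R$ of determinant $-1$. Composing with $R$ when necessary, and tripling $\eta$, proves (10).

We may assume $\eta\le\frac12$, since otherwise John's theorem gives the result.

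*Step 2: a measure on approximate symmetries.* Let $\theta\in(0,1]$ be a constant depending only on $G$, to be fixed below. With $d\rho$ the Haar probability measure on $G$, put
$$\ell(\rho)=\|g\circ\rho-g\|,\qquad\beta=\theta/\eta,\qquad Z=\int_Ge^{-\beta\ell}d\rho,\qquad d\mu=Z^{-1}e^{-\beta\ell}d\rho.$$
Since $\ell(\rho)\le C\|\rho-I\|$, we have $Z\ge c\eta^{\dim G}$. Jensen's inequality gives
$$\int\ell\,d\mu\le\beta^{-1}\log\int e^{\beta\ell}d\mu=\beta^{-1}\log\frac1Z\le C\theta^{-1}\eta\log\frac1\eta.\tag{11}$$

*Step 3: a spectral gap.* Let $\pi$ be a nontrivial irreducible unitary representation of $G$. Every nonzero vector has a proper stabilizer. Its orbit has an invariant tubular neighbourhood that retracts equivariantly onto it. By compactness, there is $\theta_\pi>0$ such that every open ball of radius $\theta_\pi$ centred in the shell $\{\frac12\le|v|\le1\}$ lies in one of these neighbourhoods.

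For a unit vector $\xi$, define
$$s(A)=Z^{-1}\int_Ge^{-\beta\|\Phi(A\rho)-g\|}\,\pi(\rho)\xi\,d\rho.$$
This map is continuous, and $s(A\rho)=\pi(\rho)^{-1}s(A)$. If $\|\Phi(A)-g\|\le\eta$, then $\|\Phi(A\rho)-g\|$ differs from $\ell(\rho)$ by at most $\eta$, so
$$|s(A)-\pi(\mu)\xi|\le e^\theta-1.$$
By (10), the whole image of $s$ lies within $e^\theta-1$ of the orbit of $\pi(\mu)\xi$.

If $e^\theta-1<\theta_\pi$ and $|\pi(\mu)\xi|\ge\frac12$, then composing $s$ with one of the retractions contradicts Lemma 6.1. Thus
$$e^\theta-1<\theta_\pi\quad\Longrightarrow\quad\|\pi(\mu)\|\le\tfrac12.$$

If $G\ne SO(2)$, then $G$ is semisimple. Fix $\theta$ small enough for the finitely many $\pi$ that occur in $\operatorname{gap}_{r_0}$. If $G=SO(2)$, then $\theta_\pi=\frac12$ works for every $\pi$, because $\mathbb C\setminus\{0\}$ retracts equivariantly onto the circle. In that case take $\theta=\frac14$. Using Varjú's theorem in the first case, we obtain
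$$\operatorname{gap}_r(\mu)\ge c(\log r)^{-a}\tag{12}$$
for all $r\ge C$, where $a=0$ for $SO(2)$ and $a=2$ otherwise.

*Step 4: averaging.* Let $T\phi=\int\phi\circ\rho\,d\mu(\rho)$. This is a contraction in the sup norm. Put $L=\lceil1/\eta\rceil$ and $P=J_Lg$, so that $\|P-g\|\le C\eta$. Let $\bar P$ be the mean of $P$.

The group $G$ is transitive on $S(\mathbb F^n)$. So the mean-zero polynomials of degree at most $L$ split into nontrivial irreducible representations, with highest weights of length at most $CL$. On each of these, $T$ is the adjoint of $\pi(\mu)$. On polynomials of degree at most $L$, the sup norm is at most $CL^{dn}$ times the $L^2$ norm. Hence (12) gives
$$\|T^jP-\bar P\|\le CL^{dn}\exp\big(-cj(\log L)^{-a}\big)\le\eta$$
for some integer $j\le C\log^{a+1}(1/\eta)$.

On the other hand, $\|T^jg-g\|\le j\|Tg-g\|\le j\int\ell\,d\mu$. Combining these estimates with (11) gives
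$$\|g-\bar P\|\le C\eta\log^{a+2}(1/\eta).$$
Since $g\ge c$, we have $\delta(Y)\le\log(\max g/\min g)\le C\|g-\bar P\|$. This proves Theorem B. ∎

## 7. Proof of Corollary C

Since $\delta_2\le\delta_n$, it suffices to prove $\delta(X)\le C\delta_2(X)\log N$. This follows by a standard type and cotype argument.

Put $\lambda=e^{2\delta_2(X)}$. The ratio of $\|x+y\|^2+\|x-y\|^2$ to $2\|x\|^2+2\|y\|^2$ lies in $[\lambda^{-1},\lambda]$. Let $(w_{ji})$ be the Walsh matrix of order $2^s$. Iterating $s$ times gives
$$\lambda^{-s}\sum_i\|x_i\|^2\le2^{-s}\sum_j\Big\|\sum_iw_{ji}x_i\Big\|^2\le\lambda^s\sum_i\|x_i\|^2.$$
Replace $x_i$ by $\gamma_ix_i$, where the $\gamma_i$ are independent standard real Gaussians, and take expectations:
$$\lambda^{-s}\sum_i\|x_i\|^2\le\mathbb E\Big\|\sum_i\gamma_ix_i\Big\|^2\le\lambda^s\sum_i\|x_i\|^2.\tag{13}$$

Take $s=\lceil2\log_2(dN)\rceil$. By Carathéodory's theorem for cones, any finite family of vectors can be replaced by at most $2^s$ vectors with the same $\sum x_i\otimes_{\mathbb R}x_i$ and the same $\sum\|x_i\|^2$. The first sum determines the law of the Gaussian vector. So (13) holds for all finite families.

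Kwapień's theorem [K] bounds the multiplicative distance to Hilbert space by the product of the Gaussian type 2 and cotype 2 constants. Therefore $e^{\delta(X)}\le\lambda^s$, that is, $\delta(X)\le2s\,\delta_2(X)$. ∎

## References

[AF] G. Aishwarya, D. Faifman, *Stability in the Banach isometric conjecture and nearly monochromatic Finsler surfaces*, arXiv:2405.02440.

[AnF] A. Andreotti, T. Frankel, *The Lefschetz theorem on hyperplane sections*, Ann. of Math. 69 (1959), 713–717.

[BHJM] G. Bor, L. Hernández Lamoneda, V. Jiménez-Desantiago, L. Montejano, *On the isometric conjecture of Banach*, Geom. Topol. 25 (2021), 2621–2642.

[BM] J. Bracho, L. Montejano, *On the complex Banach conjecture*, arXiv:2006.00336.

[DK] D. D'Acunto, K. Kurdyka, *Explicit bounds for the Łojasiewicz exponent in the gradient inequality for polynomials*, Ann. Polon. Math. 87 (2005), 51–61.

[D+] X. Dai, W. Deng, Y. Shi, T. Wu, Y. Yang, *The complex Banach isometric conjecture*, arXiv:2609.26286.

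[G] M. Gromov, *A geometrical conjecture of Banach*, Math. USSR-Izv. 1 (1967), 1055–1064.

[IMN] S. Ivanov, D. Mamaev, A. Nordskova, *Banach's isometric subspace problem in dimension four*, Invent. Math. 233 (2023), 1393–1425.

[K] S. Kwapień, *Isomorphic characterizations of inner product spaces by orthogonal series with vector valued coefficients*, Studia Math. 44 (1972), 583–595.

[L] P. Leonard, *G-structures on spheres*, Trans. Amer. Math. Soc. 157 (1971), 311–327.

[LY] X. Lu, K. Yang, *A proof of Banach's isometric conjecture*, arXiv:2608.13536.

[M] J. Milnor, *On the Betti numbers of real varieties*, Proc. Amer. Math. Soc. 15 (1964), 275–280.

[NS] D. J. Newman, H. S. Shapiro, *Jackson's theorem in higher dimensions*, in: On Approximation Theory, Birkhäuser, 1964, 208–219.

[S] J.-P. Serre, *Groupes d'homotopie et classes de groupes abéliens*, Ann. of Math. 58 (1953), 258–294.

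[V] P. P. Varjú, *Random walks in compact groups*, Doc. Math. 18 (2013), 1137–1175; arXiv:1209.1745.

[Y] Y. Yomdin, *The geometry of critical and near-critical values of differentiable mappings*, Math. Ann. 264 (1983), 495–515.

[Z] N. Zhang, *A solution to Banach conjecture*, arXiv:2512.04628.
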